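# Doubling under synthetic Ricci bounds: false for CD, true for noncollapsed RCD

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rizzi showed that doubling can raise the measure contraction exponent of a space by one. We show that it can destroy every measure contraction property, even for a smooth non-branching CD(0,n) space with its n-dimensional Hausdorff measure. We then prove that the double of every noncollapsed RCD(K,n) space is RCD(K,n). This is the doubling case of a conjecture of Kapovitch, Ketterer and Sturm.

## 1. Introduction

The double $\hat X$ consists of two copies of $X$ glued along $\partial X$. Perelman proved that doubling preserves Alexandrov lower curvature bounds. For each $N\ge5$, Rizzi [R] found a smooth MCP$(0,N-1)$ space whose double has optimal exponent $N$. He asked whether 5 is optimal, and whether gluing theorems hold for essentially non-branching CD spaces.

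**Known negative results.** Rizzi and Stefani [RS] found collapsed RCD$(0,N)$ spaces, $N\ge10$, whose doubles satisfy no CD$(K,\infty)$. The half-line with the degenerate measure $x\,dx$ has a double satisfying no MCP$(0,N)$ [BM].

**Known positive results.** Doubling preserves the RCD condition for convex Riemannian domains [PS], for Alexandrov spaces with Hausdorff measure [KKS], and for noncollapsed limits of manifolds with convex boundary [K3, Theorem 5.3]. Ketterer [K2] gave sharp criteria for weighted Riemannian manifolds. The noncollapsed RCD case is conjectured in [KKS, Conjecture 1.6].

The recent preprint [Eq] concerns conditions equivalent to the doubling property. I have not seen its full text and use none of its results. I claim no priority for the conditional implications in §§5–6.

**Theorem A.**

1. For all $1<a<b<\infty$ there is a compact interval with smooth positive density which satisfies MCP$(0,N)$ iff $N\ge a$, and whose double satisfies MCP$(0,N)$ iff $N\ge b$.
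2. Give $\mathbb R^n$, $n\ge2$, a non-Euclidean norm with smooth, positively curved unit sphere. Let $X$ be any convex body with smooth boundary, with the induced distance and $\mathcal H^n$. Then $\hat X$ satisfies no MCP$(K,N)$ with $K\in\mathbb R$ and $N<\infty$.

Part 1 is elementary and extends Rizzi's theorem to all $N>2$. The spaces in part 2 are non-branching and CD$(0,n)$ [V], so they answer his second question negatively without weights or collapse. The main result is that infinitesimal Hilbertianity restores Perelman's theorem.

**Theorem B.** Let $(X,d,\mathcal H^n)$ be RCD$(K,n)$, with $n\ge2$ and $\partial X\ne\emptyset$. Put $\rho=d(\cdot,\partial X)$. Then:

1. $(\hat X,\hat d,\mathcal H^n)$ is RCD$(K,n)$;
2. $\Delta\rho\le-K\rho$ on $X\setminus\partial X$;
3. $\mathcal H^{n-1}|_{\partial X}$ is locally Ahlfors regular.

Bruè, Naber and Semola [BNS, §7] established the Laplacian comparison and Ahlfors regularity for limits of smooth manifolds, and left the general case open. I do not treat the gluing of two different spaces.

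The core is §4, which proves Bochner's inequality across almost flat boundary for harmonic functions vanishing there. Sections 5 and 6 turn this inequality into statements 2 and 1. Section 7 handles the other boundary points.

## 2. Proof of Theorem A

**1.** On $[0,1]$ take the density $h=(1+cx)^{(b-1)/c}$, where $1+c=(b-1)/(a-1)$. On an interval or a circle, MCP$(0,N)$ says that $h(x_0+t(x-x_0))\ge t^{N-1}h(x)$ along minimizing segments. Equivalently, $(x-x_0)(\log h)'(x)\le N-1$ a.e.

Here $(\log h)'=(b-1)/(1+cx)$, so on $[0,1]$ the supremum of the left side is $a-1$. On the doubled circle, $x-x_0$ ranges over $(-1,1)$ for every $x$, so the supremum is $b-1$.

**2.** Suppose $\hat X$ satisfies MCP$(K,N)$. By blow-up and stability of MCP [Oh], the double of each tangent half-space satisfies MCP$(-1,N)$. Write this half-space as $\{x_n\ge0\}$, and the dual unit ball as
$$\{(\xi,\xi_n):-\beta(\xi)\le\xi_n\le\alpha(\xi)\},\qquad \beta(\xi)=\alpha(-\xi).$$
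Put $\alpha^*=\alpha-\xi\cdot\nabla\alpha>0$ and $\beta^*=\beta-\xi\cdot\nabla\beta>0$.

Fix an interior point $o$ of one copy. The geodesic to an interior point $y$ of the other copy is unique. It is the broken line through the boundary point $z$ minimizing the strictly convex function $\|z-o\|+\|y-z\|$. Minimality means that the unit covectors of its two segments have the same tangential part $\xi$. The incoming and outgoing velocities are therefore $(-\nabla\beta,-1)/\beta^*$ and $(-\nabla\alpha,1)/\alpha^*$.

Use $z$ and the distance from $o$ as coordinates. Up to a constant, the density of the measure is $1/\beta^*$ just before the crossing and $1/\alpha^*$ just after it. MCP says that this density, divided by a positive continuous function of the distance, is nonincreasing along rays. So it cannot jump up, and $\alpha^*\ge\beta^*$. Replacing $\xi$ by $-\xi$ gives equality.

Thus $\alpha-\beta$ is 1-homogeneous and smooth at 0, hence a linear function $\ell$. The map $(\xi,\xi_n)\mapsto(\xi,\ell(\xi)-\xi_n)$ preserves the dual ball. Its adjoint is a nontrivial linear isometry fixing $\{x_n=0\}$ pointwise.

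Every hyperplane is parallel to a tangent hyperplane of $X$. The isometry group of the norm preserves an inner product, so it contains all orthogonal reflections for that product. The norm is then Euclidean, a contradiction. ∎

## 3. Preliminaries for Theorem B

From now on spaces are noncollapsed: $m=\mathcal H^n$. The *volume ratio* of a ball is $m(B_r(x))/(\omega_nr^n)$, and $\Theta(x)$ is its limit as $r\to0$. A *regular boundary point* has a half-space as tangent cone, and $\partial X$ is the closure of the set of these points. Put $\Omega=X\setminus\partial X$ and $\sigma=\mathcal H^{n-1}|_{\partial X}$.

Laplacian inequalities are weak, so on open sets meeting $\partial X$ they include a Neumann condition. A *test function* is nonnegative, Lipschitz and compactly supported, with bounded Laplacian. Integrals and averages use $m$ unless stated otherwise.

We use the following known results.

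**(F1) Volume and cones** [DG, K1]. Bishop–Gromov holds, and $\Theta$ is positive and lower semicontinuous. Noncollapsing sequences subconverge, with convergence of volume. An RCD$(0,n)$ space with constant volume ratio at a point is a cone with that vertex. The vertices of a cone form a Euclidean factor. For $n\ge3$, a cone is noncollapsed RCD$(0,n)$ iff its cross-section is noncollapsed RCD$(n-2,n-1)$. Two-dimensional cones with boundary are convex sectors.

**(F2) Boundary** [BNS, Theorems 1.2, 1.4, 1.8, Remark 1.3, §8]. We have $\Theta\le\frac12$ on $\partial X$, and $\sigma$-a.e. point is a regular boundary point. On bounded sets, $\sigma(B_r)\le Cr^{n-1}$ and $m(\{\rho<r\})\le Cr$. The measures $\sigma$ converge weakly under noncollapsed convergence. Suppose $x\in\partial X$, $|K|$ is small, and $B_{32}(x)$ has volume ratio close to $\frac12$. Then $B_1(x)$ is close to a half-ball, and $\sigma(B_r(y))=(1\pm\varepsilon)\omega_{n-1}r^{n-1}$ for $y\in\partial X\cap B_1(x)$ and $r<1$.

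**(F3) Transformation** [BNS, Proposition 3.13], after Cheeger, Jiang and Naber. A splitting map is a harmonic map with bounded gradient whose Gram matrix is close to $I$ in mean. Suppose $|K|$ is small and all balls $B_s(x)$, $s\le1$, are sufficiently close to half-balls. Then a sufficiently good splitting map $B_2(x)\to\mathbb R^{n-1}$ is $\varepsilon$-splitting on each $B_s(x)$ after a linear change of target. The same holds for almost Euclidean balls and target $\mathbb R^n$.

**(F4) Calculus** [G, H]. If $g$ and $\Delta g$ are locally Lipschitz, then $|\nabla g|^2\in W^{1,2}_{loc}$ and
$$\tfrac12\Delta|\nabla g|^2\ge|\operatorname{Hess}g|^2+\langle\nabla g,\nabla\Delta g\rangle+K|\nabla g|^2,\qquad \operatorname{tr}\operatorname{Hess}g=\Delta g.$$
Cutoffs with controlled gradient and Laplacian exist. Also $\Delta d_x^2\le4n$ where $|K|d_x^2$ is small.

**(F5) Elliptic theory** [BB, J, JLZ]. We use the comparison principle, the De Giorgi–Moser estimates, Gaussian bounds for the heat kernel and its gradient, and
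$$\sup_{B_{r/2}}|\nabla g|\le C\Big(r^{-1}\sup_{B_r}|g|+r\sup_{B_r}|\Delta g|\Big),\qquad r\le1.$$
Moser's estimates give $p=p(n)\in(1,2)$ such that $\Delta h\ge-c$ on $B_2$, with $c\ge0$, implies
$$\|h\|_{W^{1,p}(B_1)}\le C(\|h\|_{L^1(B_2)}+c).\tag{3.1}$$
Where $\sigma$ is Ahlfors regular, $\partial X$ satisfies the capacity density condition. There, harmonic functions with zero boundary values satisfy uniform boundary Hölder estimates. Since regular boundary points are dense in $\partial X$, a continuous function with zero Sobolev boundary values vanishes on $\partial X$.

**(F6) Stability** [AH]. Rellich compactness holds along convergent sequences of spaces. Locally uniformly convergent functions with uniformly bounded Laplacians converge strongly in $W^{1,2}_{loc}$.

Call $f\in W^{1,2}_{loc}(O)$ *admissible* on an open set $O$ if it is nonnegative, harmonic in $O\cap\Omega$, and vanishes on $O\cap\partial X$ in the Sobolev sense. Such an $f$ is subharmonic on $O$: test with $\phi\min(f/s,1)$ and let $s\to0$. We consider three properties of $X$.

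- **(B)** For every admissible $f$ on $O$ and every test function $\phi$ supported in $O$, we have $\int|\nabla f|^2(\Delta\phi-2K\phi)\ge0$.
- **(L)** $\Delta\rho\le-K\rho$ on $\Omega$.
- **(T)** $\sigma(B_r(x))\ge cr^{n-1}$ for small $r$, locally uniformly in $x\in\partial X$.

**Lemma 1.** If $h\in W^{1,2}_{loc}(O\cap\Omega)$ and $h,|\nabla h|\in L^2_{loc}(O)$, then $h\in W^{1,2}_{loc}(O)$.

*Proof.* For a.e. pair of endpoints, the geodesic has tangent cone $\mathbb R^n$ at a.e. time. Tangent cones vary continuously along the interior of a geodesic [D], so these geodesics avoid $\partial X$. The segment inequality therefore gives the $(1,1)$-Poincaré inequality for the pair $(h,|\nabla h|)$ on all small balls in $O$. Hence a multiple of the maximal function of $|\nabla h|$ is a local Hajłasz gradient of $h$ in $L^2$. ∎

**Lemma 2.** Assume (L).

(a) If $g$ vanishes on $\partial X$ and $|g|,|\Delta g|\le1$ on $B_1(x)\cap\Omega$, then $|g(x)|\le C(K,n)\rho(x)$.

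(b) If $K=0$ and $y\in\partial X$, then $m(B_R(y))\le C(n)R\,\sigma(\bar B_{3R}(y))$.

*Proof.* (a) Fix a small $s=s(K,n)$. We may assume $\rho(x)<s$. On $B_s(x)\cap\Omega$, the function $b=\rho-\rho^2/(8s)\ge0$ satisfies $\Delta b\le-1$. Compare $\pm g$ with $s^{-2}d_x^2+(1+4ns^{-2})b$.

(b) Put $\phi=(3R-2\rho-d_y)_+$. Then $\langle\nabla\rho,\nabla\phi\rangle\le-1$ on $\{\phi>0\}\supset B_R(y)$. Covering $\partial X\cap\bar B_{3R}(y)$ efficiently by small balls gives cutoffs $\psi\to1$ a.e. which vanish near this set and satisfy $\int|\nabla\psi|\le C\sigma(\bar B_{3R}(y))+o(1)$. Now use $\int\langle\nabla\rho,\nabla(\psi\phi)\rangle\ge0$. ∎

Finally, Lipschitz functions on $\hat X$ are pairs of Lipschitz functions agreeing on the null set $\partial X$. Relaxing their energy gives, as in [PS],
$$W^{1,2}(\hat X)=\{h\pm g:\ h\in W^{1,2}(X),\ g\in W^{1,2}_0(\Omega)\},\tag{3.2}$$
where the sign indicates the copy. The energy is the sum of the energies of the two copies. So $\hat X$ is infinitesimally Hilbertian. Its Laplacian is that of $X$ on even functions and the Dirichlet Laplacian on odd functions.

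## 4. Bochner's inequality across almost flat boundary

**Proposition 3.** There is $\delta=\delta(n)>0$ with the following property. Let $q\in\partial X$ have $\Theta(q)>\frac12-\delta$, let $f$ be admissible near $q$, and put $v=|\nabla f|^2$. Then $|\operatorname{Hess}f|\in L^2$ near $q$, and
$$\int\langle\nabla\phi,\nabla v\rangle+2\int\phi\,(|\operatorname{Hess}f|^2+Kv)\le0\tag{4.1}$$
for all Lipschitz $\phi\ge0$ supported near $q$.

We complete $f$ to a system of harmonic coordinates. The other coordinates satisfy Bochner's inequality across $\partial X$, and $\operatorname{tr}\operatorname{Hess}f=0$ transfers it to $f$ up to quadratic errors. The work is to show that these errors vanish.

In this section $C$ depends only on $n$, and $\varepsilon$ denotes quantities tending to zero with $\delta$. Greek indices run up to $n$, Latin tensor indices up to $n-1$, and repeated indices are summed.

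### 4.1 Normalization

Rescale so that $|K|\le\delta^2$, $f$ is defined on $B_{1/\delta}(q)$, and all balls of radius at most $1/\delta$ centred on $\partial X\cap B_{1/\delta}(q)$ have volume ratio above $\frac12-\delta$. Choose a harmonic map $u$ to $\mathbb R^{n-1}$ approximating the tangential coordinates of the half-space, on a ball whose radius tends to infinity as $\delta\to0$. Put
$$U=(u,f),\qquad G^{\alpha\beta}=\langle\nabla U^\alpha,\nabla U^\beta\rangle,\qquad D_\alpha=\langle\nabla U^\alpha,\nabla\,\cdot\,\rangle.$$

For $x\in\partial X\cap B_{100}(q)$ and $r\le100$, let $W(x,r)=B_r(x)\cap\{\rho>r/10\}$. Let $A(x,r)$ be the block-diagonal part of $\operatorname{avg}_{W(x,r)}G$, with blocks of sizes $n-1$ and 1. Write $a(x,r)^2$ for its last entry.

To *normalize at $(x,r)$* means to divide distances by $r$ and replace $U$ by $A^{-1/2}(U-U(x))/r$, where $A=A(x,r)$. The Gram matrix becomes $G_{x,r}=A^{-1/2}GA^{-1/2}$. A *blow-up sequence* is any sequence of normalized configurations with $\delta\to0$.

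**Claim.** Unless $f$ vanishes near $q$, the matrices $A$ are invertible for small $\delta$. Along a subsequence of any blow-up sequence, the spaces converge to $\mathbb R^n_+$, $\rho\to z_n$, and $U$ converges locally uniformly to the identity, up to an orthogonal map of $\mathbb R^{n-1}$.

For the spaces, $\rho$ and $u$, this follows from (F2) and (F3). For $f$, fix $z_0\in W(x,r)$. Flatness at all scales joins each $z\in\Omega\cap B_{Lr}(x)$ to $z_0$ by a Harnack chain of length at most $C_L(1+\log_+(r/\rho(z)))$. Thus
$$0<f(z)\le C'_L(r/\rho(z))^{C''_L}f(z_0).$$
By the tubular volume bound, a small power of $f/f(z_0)$ has bounded mean. Since $f$ is subharmonic, $f/f(z_0)$ is locally uniformly bounded, and it is equicontinuous by (F5). Any limit is positive and harmonic on the open half-space and vanishes on its boundary. It is therefore a positive multiple of $z_n$. With (F6), this proves the claim.

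In particular $G_{x,r}\to I$ in $L^1_{loc}$ of the open half-space. Iterating over dyadic scales gives, for $y\in\partial X\cap B_{4r}(x)$ and $s\le4r$,
$$\tfrac12(s/r)^\varepsilon A(x,r)\le A(y,s)\le2(r/s)^\varepsilon A(x,r).\tag{4.2}$$
The gradient estimate then gives, on $B_r(x)$,
$$|G_{x,r}|\le C(r/\rho)^\varepsilon,\qquad |G^{ij}_{x,r}|\le C.\tag{4.3}$$

Define two excesses:
$$e(x,r)=\delta r+\operatorname{avg}_{W(x,r)}|G_{x,r}-I|,\qquad E(x,r)=\delta r+\operatorname{avg}_{B_r(x)}\big((r/\rho)^{1/2}|G_{x,r}-I|\big).$$
With $s_k=2^{2-k}r$, they satisfy
$$E(x,r)\le Ce(x,r)+C\sum_{k\ge0}2^{-k/4}\,r^{1-n}\int_{B_{3r}(x)}e(y,s_k)\,d\sigma(y).\tag{4.4}$$
Indeed, consecutive sets in the chain $W(x,r),W(y,s_0),W(y,s_1),\dots$ overlap in a definite proportion. So (4.2) gives
$$\operatorname{avg}_{W(y,s_l)}|G_{x,r}-I|\le Ce(x,r)+C\sum_{k\le l}2^{\varepsilon k}e(y,s_k).$$
Each point of $B_r(x)\cap\{s_l/4<\rho\le s_l/2\}$ lies in $W(y,s_l)$ for a set of $y\in B_{3r}(x)$ of $\sigma$-measure at least $s_l^{n-1}/C$. By Fubini, this layer contributes to $E$ at most $C2^{-l/2}$ times the $\sigma$-average of the last display. Summing over $l$ proves (4.4). In particular $e,E\le\varepsilon$.

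We also use the identity
$$2\operatorname{Hess}U^\beta(\nabla U^\alpha,\nabla U^\nu)=D_\alpha G^{\beta\nu}+D_\nu G^{\beta\alpha}-D_\beta G^{\alpha\nu}.\tag{4.5}$$
Where $G$ is invertible, the contraction of (4.5) with $(G^{-1})_{\alpha\nu}$ vanishes by (F4). Hence, wherever $|G|\le C$,
$$|2D_\alpha G^{\alpha\beta}-D_\beta\operatorname{tr}G|\le C|G-I|\,|\nabla G|.\tag{4.6}$$
Where $|G-I|\ge\frac12$, this bound is trivial.

### 4.2 The linearized problem

A *linear solution* is a symmetric matrix field $h$ on $B_1\subset\mathbb R^n$ such that
$$\|h\|_{L^1}\le C,\qquad \operatorname{div}\big(h-\tfrac12(\operatorname{tr}h)I\big)=0,\qquad \Delta h\ge0\ \text{ as a matrix.}$$
Put $\omega(y,\lambda)=\operatorname{avg}_{B_\lambda(y)}|h-\operatorname{avg}_{B_\lambda(y)}h|$.

**Lemma 4.** For $|y|\le\frac14$ and $\lambda\le\frac1{100}$ we have $\omega(y,\lambda)\le C$. Moreover,
$$\int_{\{y_n=0,\ |y|\le1/4\}}\omega(y,\lambda)^2\,dy\le C\lambda.$$
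If $\partial_n\Delta h=0$, the last bound improves to $C\lambda^{3/2}$.

*Proof.* Put $\mu=\Delta h$ and $\tau=\operatorname{tr}\mu$. Then $\tau(B_{7/8})\le C$ and $\operatorname{div}(\mu-\frac12\tau I)=0$. Test this with $\zeta(t)(z-y)$, where $t=|z-y|$ and $\zeta'\le0$:
$$\int\big((n-2)\zeta+t\zeta'\big)\,d\tau=2\int t\zeta'\,d\mu(\partial_t,\partial_t)\le0.$$
So $\tau_s(y):=s^{2-n}\tau(B_s(y))$ is nondecreasing in $s$, and $\tau_s(y)\le C$ for $s\le\frac14$. The Riesz representation of $h$ and Poincaré's inequality give
$$\omega(y,\lambda)\le C\lambda+C\sum_{s\text{ dyadic},\ \lambda\le s\le1/4}(\lambda/s)\,\tau_s(y).$$
This proves the first bound. On the hyperplane,
$$\int\tau_s^2\,dy\le C\int\tau_s\,dy\le Cs\,\tau(B_{1/2}\cap\{|z_n|<s\}).$$
This is at most $Cs$, and at most $Cs^2$ if $\partial_n\mu=0$. Minkowski's inequality bounds $\|\omega\|_{L^2}$ by $C\lambda^{1/2}$ and $C\lambda\log(1/\lambda)$ respectively. ∎

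**Lemma 5.** Along a blow-up sequence, $h_k=(G-I)/E$ subconverges in $L^1(B_t)$ for every $t<1$. Extend the limit $h$ by reflection, with $h^{in}$ odd and the other entries even. Then $h$ is a linear solution. If also $E^{-1}\operatorname{Hess}f\to0$ in $L^2_{loc}$ of the open half-ball, then $\partial_n\Delta h=0$.

*Proof.* **Compactness.** By (4.3), $G\to I$ in every $L^s(B_1)$, $s<\infty$. Note that $|K|r^2/E\to0$. Bochner's inequality for constant combinations of the $U^\alpha$ gives $\Delta h_k\ge-o(1)I$ on compact subsets of the open half-ball. The tangential block satisfies this on all of $B_1$.

By (3.1), $h_k$ is bounded in $W^{1,p}$ on these compact sets, and its tangential block is bounded in $W^{1,p}(B_t)$. The weight $\rho^{-1/2}$ in $E$ prevents concentration at the boundary. This gives convergence.

**Interior equations.** For smooth $\psi$ supported in the open half-ball,
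$$\Delta\psi(U)=G^{\alpha\beta}\psi_{\alpha\beta}(U),\qquad\int\psi(U)D_\alpha h_k=-\int h_k\,G^{\alpha\beta}\psi_\beta(U).$$
Thus $\Delta h\ge0$ there, and $D_\alpha h_k\to\partial_\alpha h$ weakly. Put $S=h-\frac12(\operatorname{tr}h)I$. By (4.6) and Hölder's inequality, $\operatorname{div}S=0$ off $\{z_n=0\}$.

**Boundary conditions.** If $\psi\in C_c^\infty(B_1)$ is even in $z_n$, then $\psi_n(U)$ vanishes on $\partial X$. So the formula for $\Delta\psi(U)$ holds across $\partial X$, and $\Delta(h^{ij})\ge0$ on all of $B_1$.

Next let $Y$ be a smooth, compactly supported, divergence-free field with $Y_i$ even and $Y_n$ odd. Since $Y_n(U)$ vanishes on $\partial X$,
$$0=\int\langle\nabla U^\alpha,\nabla Y_\alpha(U)\rangle=E\int h_k^{\alpha\beta}\,(\partial_\beta Y_\alpha)(U).$$
Passing to the limit and using symmetry, $\operatorname{div}S$ annihilates all compactly supported divergence-free fields. It is therefore curl-free.

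Now mollify $h$ in the tangential variables. This preserves everything proved so far, and it suffices to verify the two differential conditions for the mollification. The equation $\partial_nS^{\alpha n}=-\partial_iS^{\alpha i}$ shows that $S^{\alpha n}$ has one-sided traces. By parity,
$$(\operatorname{div}S)_n=0,\qquad(\operatorname{div}S)_i=2S^{in}(\cdot,0+)\,\mathcal H^{n-1}|_{\{z_n=0\}}.$$
Such a field is curl-free only if it is zero. So $\operatorname{div}S=0$ and $S^{\alpha n}\in W^{1,1}_{loc}$.

The tangential block has measure Laplacian, so it is also in $W^{1,1}_{loc}$. Since $h^{in}=S^{in}$ and $h^{nn}=2S^{nn}+h^{ii}$, all of $h$ and its tangential derivatives lie in $W^{1,1}_{loc}$. Differentiating the equation gives $\Delta S^{\alpha n}\in L^1_{loc}$. Hence $\Delta h$ is a measure whose part on the hyperplane is $\operatorname{diag}(\mu',\operatorname{tr}\mu')$, where $\mu'\ge0$ is the corresponding part of $\Delta(h^{ij})$. Thus $\Delta h\ge0$.

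**The last assertion.** The identity (4.5) gives $\partial_\alpha h^{n\nu}+\partial_\nu h^{n\alpha}=\partial_nh^{\alpha\nu}$. This holds on all of $B_1$ because $h\in W^{1,1}_{loc}$. Taking $\nu=n$ shows that $h^{nn}$ is constant. Positivity of $\Delta h$ then forces $\Delta h^{n\alpha}=0$. Applying $\Delta$ to the identity gives $\partial_n\Delta h=0$. ∎

**Lemma 6.** For each $\lambda\le\frac1{100}$ there is an integer $b=b(n,\lambda)$ such that, when $\delta$ is small in terms of $n$ and $\lambda$, the quantity
$$T=r^{1-n}\int_{B_{r/4}(x)}e(y,\lambda r)^2\,d\sigma(y)$$
satisfies
$$T\le C\lambda E(x,r)^2,\tag{4.7}$$
$$T\le C\lambda^{3/2}E(x,r)^2+\frac{2^b\,r^{2-n}}{a(x,r)^2}\int_{B_r(x)\cap\{\rho>2^{-b}r\}}|\operatorname{Hess}f|^2.\tag{4.8}$$
The constant $C$ does not depend on $\lambda$.

*Proof.* The mean of the reflected $h$ on a ball centred on the hyperplane is block-diagonal. So along a blow-up sequence with $y_k\to y$,
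$$\limsup e(y_k,\lambda r)/E\le\lambda+C\omega(y,\lambda).$$
Lemmas 4 and 5 and the convergence of $\sigma$ now prove (4.7) by contradiction.

If (4.8) failed with $b\to\infty$ and $\delta\to0$, then (4.7) would force $E^{-1}\operatorname{Hess}f\to0$ in $L^2_{loc}$ after normalization. The improved bound in Lemma 4 then gives a contradiction. ∎

**Lemma 7.** Normalize at $(x,r)$ and put $Z=B_{1/2}(x)\cap\{\rho>1/200\}$. For small $\delta$,
$$\int_Z|\nabla G|+\int_{B_{1/2}(x)}|\nabla G^{ij}|\le CE,\qquad\int_Z|G-I|\big(|G-I|+|\nabla G|\big)\le CE^2.$$

*Proof.* The estimate (3.1) gives the first bound, and also $\|\nabla G\|_{L^p}\le CE$ on a fixed neighbourhood of $Z$. It remains to show $\|G-I\|_{L^{p'}(Z)}\le CE$, where $p'=p/(p-1)>2$.

For $y\in Z$ and $t\le t_0=10^{-4}$, put $G_t(y)=\operatorname{avg}_{B_t(y)}G$ and
$$\bar e(y,t)=\delta rt+\operatorname{avg}_{B_t(y)}\big|G_t(y)^{-1/2}\,G\,G_t(y)^{-1/2}-I\big|.$$
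These balls are almost Euclidean by (F1), so (F3) applies and $\bar e\le\varepsilon$. The interior part of the proof of Lemma 5 and the bound $\omega\le C$ give $\bar e(y,\lambda t)\le C_0(n)\bar e(y,t)$, for $\delta$ small in terms of $\lambda$.

Fix $\lambda=\lambda(n)$ with $C_0\le\lambda^{-1/(2p')}$, and put $t_k=\lambda^kt_0$. Since $\bar e(y,t_0)\le CE$ and $G$ is bounded near $Z$,
$$\|G_{t_k}-G_{t_{k+1}}\|_{L^\infty(Z)}\le Ct_k^{-1/(2p')}E.$$
Poincaré's inequality bounds the $L^1(Z)$ norm of the same difference by $Ct_kE$. Its $L^{p'}$ norm is therefore at most $Ct_k^{1/(2p')}E$. Sum over $k$, and use $|G_{t_0}-I|\le CE$. ∎

### 4.3 A first growth bound

Fix $\gamma\in(0,\frac1{100})$, to be chosen later, and a Lipschitz $\phi\ge0$ supported in $B_{1/2}(q)$. Constants $C_*$ may depend on all the data, but not on the scale or on the integer $J$ below.

For $r\le1$ put $\mathcal I(r)=\sup_{s\le r}\int_{B_{1+2r}(q)}e(y,s)^2\,d\sigma$. Integrating (4.7) and the square of (4.4) gives $\mathcal I(\lambda r/4)\le C\lambda\,\mathcal I(r)$. Take $\lambda$ small in terms of $\gamma$, then $\delta$ small, and iterate. Together with (4.4) and (4.2), this gives
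$$\int_{B_1(q)}\big(e(x,r)^2+E(x,r)^2\big)\,d\sigma\le C_*r^{1-\gamma},\qquad a(x,r)^2\le C_*r^{-\gamma}.\tag{4.9}$$
By Lemma 7, the integral of $|\nabla v|$ over $B_{1/2}(q)\cap\{r/200<\rho<r/4\}$ is at most $C\int_{B_1(q)}a^2E\,d\sigma\le C_*r^{1/4}$. Hence $|\nabla v|\in L^1(B_{1/2}(q))$.

For $r=2^{-j}$ define
$$\mathcal E_j=\frac1r\int\phi\,a(x,r)^2E(x,r)^2\,d\sigma,\qquad Q_j=\int_{\{\rho>r\}}\phi\,|\operatorname{Hess}f|^2.$$
Define $\mathcal D_j$ like $\mathcal E_j$, with $e$ in place of $E$. Then $\mathcal D_j,\mathcal E_j\le C_*2^{2\gamma j}$.

Now let $\lambda=2^{-l}$ be a new parameter, with $b$ as in Lemma 6. For $j\ge10$, integrating the square of (4.4) and the estimate (4.8), and using (4.2), gives
$$\mathcal E_j\le C\sum_{k\ge-2}2^{-k}\mathcal D_{j+k}+C_*2^{-j/2},\tag{4.10}$$
$$\mathcal D_{j+l}\le C\lambda^{1/2}\mathcal E_j+C_\lambda(Q_{j+b}-Q_j)+C_*2^{-j/2}.\tag{4.11}$$
For (4.11), multiply (4.8) by $a(x,r)^2\inf_{B_r(x)}\phi$ before integrating. In both inequalities the last term comes from (4.9) and the oscillation $O(r)$ of $\phi$. The constant $C_\lambda$ depends only on $n$ and $\lambda$.

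### 4.4 The flux estimate

Fix $r=2^{-j}$ with $j\ge10$. Take an $r/100$-net $\{x_k\}$ in $\partial X\cap B_1(q)$. Take a $C/r$-Lipschitz partition of unity $\psi_k$ on $B_{3/4}(q)\cap\{\rho<r/20\}$, subordinate to the balls $B_{r/10}(x_k)$. Put
$$\mathsf A=\sum_k\psi_kA(x_k,r/4)=\operatorname{diag}(\mathsf g,\mathsf a^2),\qquad M=\mathsf a^2\mathsf g^{-1}.$$
After normalizing at $(x,r)$, we have on the part of this layer in $B_{1/2}(x)$
$$|\mathsf A-I|+|\nabla\mathsf A|+|M-I|+|\nabla M|\le CE.\tag{4.12}$$

Let $\eta$ increase smoothly from 0 to 1 on $[\frac1{100},\frac2{100}]$. Put $\eta_j=\eta(f/(r\mathsf a))$ in the layer and $\eta_j=1$ beyond it. Put $\mathsf b=\eta'(f/(r\mathsf a))/(r\mathsf a)$. Both $\nabla\eta_j$ and $\mathsf b$ are supported in $\{r/200<\rho<r/40\}$. In normalized terms,
$$|\nabla\eta_j-\mathsf b\nabla f|\le CE,\qquad|D_i\mathsf b|\le C(|G-I|+E).\tag{4.13}$$

Write $\approx$ for equality up to $C\mathcal E_j+C_*r^{1/4}$. We claim that
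$$\begin{aligned}
\int\phi\langle\nabla\eta_j,\nabla v\rangle&\approx\int\phi\,\mathsf b\,D_nG^{nn}\\
&\approx\int\phi\,\mathsf b\,M_{ik}\big(D_nG^{ik}-2D_iG^{kn}\big)\\
&\approx\int\phi\,M_{ik}\langle\nabla\eta_j,\nabla G^{ik}\rangle.
\end{aligned}\tag{4.14}$$

All the integrands are invariant under constant linear changes of $u$ and are quadratic under scaling of $f$. So errors may be estimated on each ball $B_{r/2}(x)$ in its own normalization. By Fubini and (4.9), two kinds of error are allowed:

- A normalized error $CE^2$, multiplied by $\phi$, contributes at most $C\mathcal E_j+C_*r^{1/2}$.
- A normalized error $CE$, multiplied by $|\nabla\phi|$, contributes at most $C_*\int_{B_1(q)} a^2E\,d\sigma\le C_*r^{1/4}$.

The first line of (4.14) follows from (4.13) and Lemma 7. The second follows from (4.6) with $\beta=n$, (4.12) and Lemma 7. For the third, harmonicity of $u$ gives
$$\int\phi\,\mathsf bM_{ik}D_iG^{kn}=-\int G^{kn}D_i(\phi\,\mathsf bM_{ik})\approx0,$$
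because $|G^{kn}|\le|G-I|$. Then use (4.13) again. This proves (4.14).

The matrix measure $\Delta G^{ik}-2KG^{ik}$ is nonnegative across $\partial X$. Testing it with the nonnegative matrix $\phi(1-\eta_j)M$ gives
$$\int\phi M_{ik}\langle\nabla\eta_j,\nabla G^{ik}\rangle\ge\int(1-\eta_j)\big(\langle\nabla(\phi M_{ik}),\nabla G^{ik}\rangle+2K\phi M_{ik}G^{ik}\big)\approx0.$$
Here we used (4.12) and the bound on $\nabla G^{ik}$ up to the boundary in Lemma 7.

Finally, test the interior Bochner inequality for $f$ with $\phi\eta_j$. The estimates above give
$$\int\eta_j\langle\nabla\phi,\nabla v\rangle+2\int\eta_j\phi\,(|\operatorname{Hess}f|^2+Kv)\le C\mathcal E_j+C_*2^{-j/4}.\tag{4.15}$$
In particular,
$$Q_j\le C\mathcal E_j+C_*.\tag{4.16}$$

### 4.5 Closing the estimates

For an integer $J$ put $w_j=\min(1,2^{-3\gamma(j-J)})$ and $\mathcal S=\sum_{j\ge10}w_j\mathcal E_j$. This sum is finite by §4.3. We have
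$$0\le w_{j-b}-w_j\le(2^{3\gamma b}-1)w_j,\qquad\sum_j(w_{j-b}-w_j)\le b.$$
Apply (4.10), (4.11), summation by parts and (4.16):
$$\begin{aligned}
\mathcal S&\le C\sum_{j\ge10}w_j\mathcal D_{j+l}+C_*\\
&\le C\lambda^{1/2}\mathcal S+C_\lambda\sum_{j\ge10}(w_{j-b}-w_j)Q_j+C_*\\
&\le\big(C\lambda^{1/2}+C_\lambda(2^{3\gamma b}-1)\big)\mathcal S+C_*.
\end{aligned}$$
Choose $\lambda$, which fixes $b$, and then $\gamma$, so that the coefficient of $\mathcal S$ is at most $\frac12$. Choose $\delta$ last. All these choices depend only on $n$.

Then $\mathcal S\le C_*$ independently of $J$. Hence $\sum\mathcal E_j<\infty$ and $\mathcal E_j\to0$. Letting $j\to\infty$ in (4.15) proves Proposition 3. ∎

## 5. From Bochner's inequality to Laplacian comparison

**Proposition 8.** (B) implies (L).

*Proof.* Suppose that (L) fails.

**Step 1: a barrier at the boundary.** We use the Hopf–Lax propagation of Mondino and Semola [MS]. Weak and comparison supersolutions coincide [BB]. So, after a small perturbation, there are an open $V\Subset\Omega$, constants $c,\eta>0$ and $\psi\in C(\bar V)$ with
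$$\Delta\psi=-K\rho+2c\ \text{ in }V,\qquad\max(\psi-\rho)=0,\qquad\psi\le\rho-3\eta\ \text{ on }\partial V.$$
Replace $\psi$ by $\max(\psi,\rho-2\eta)$ in $V$ and by $\rho-2\eta$ outside. Put
$$\varphi(y)=\sup_z\big(\psi(z)-d(z,y)\big).$$
Then $\varphi$ is 1-Lipschitz and $\varphi\le\rho$. Take a point where $\psi=\rho$, a nearest boundary point $o$, and a unit-speed geodesic $o_s$ from $o$ to that point. Then $\varphi(o_s)=\rho(o_s)=s$.

For $y\in B_s(o)$ with $s<\eta/2$, the supremum is attained at some $z$ in the compact set $\{\psi\ge\rho-\eta\}\subset V$, and $|d(z,y)-\rho(z)|\le s$. The heat flow $P_t$ contracts $W_1$ by the factor $e^{-Kt}$. Hence, uniformly in $y$,
$$P_t\varphi(y)\ge P_t\psi(z)-e^{-Kt}d(z,y)\ge\varphi(y)+t(2c-|K|s)+o(t).$$
So $\Delta\varphi\ge c$ near $o$.

Divide distances and $\varphi$ by a small $r$. Now $\Delta\varphi\ge cr$ on $B_{10}(o)$. Put $\kappa=2|K|r^2$, with the original $K$. Balls without a stated centre are centred at $o$. Constants below do not depend on $r$ or on the small parameter $t$.

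**Step 2: a mean value set.** We adapt Caffarelli's obstacle construction; see [BBL]. Let $H_t$ be the heat kernel and put $\mu=\varepsilon_0H_t(o,\cdot)1_{B_{t^{1/4}}}$, for a small constant $\varepsilon_0$. Minimize
$$\int\tfrac12|\nabla w|^2-\tfrac\kappa2w^2+(1-\mu)w\qquad\text{over }0\le w\in W^{1,2}_0(B_4).$$
The Lewy–Stampacchia inequality gives $\Delta w+\kappa w=\vartheta-\mu$, where $0\le\vartheta\le1$ and $\vartheta=1$ on $D=\{w>0\}$. In particular $w$ is locally Lipschitz.

Testing with the bounded solution of $-\Delta\tau=1$ in $W^{1,2}_0(B_4)$ gives $\int w\le C\varepsilon_0$. Testing with $\min(w/s,1)$ and letting $s\to0$ then gives
$$m(D)\le\varepsilon_0(1+C\kappa).\tag{5.1}$$

The subsolution estimate gives $w\le C\varepsilon_0$ on $B_3\setminus B_{1/2}$. Suppose $w(x)>0$ with $1\le d(o,x)\le2$. Then $w-d_x^2/(8n)$ is subharmonic on $D\cap B_{1/2}(x)$, so $w\ge1/(32n)$ somewhere on $\partial B_{1/2}(x)$. Fix $\varepsilon_0$ small enough to exclude this. We may then replace $w$ by $w1_{B_1}$, so that $D\subset B_1$ and the equation holds on $X$.

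Since $\Delta w\le1-\mu$, the Gaussian lower bound gives, for small $t$,
$$w\ge\int_0^T(P_s\mu-1)\,ds\ge C^{-1}\varepsilon_0T^{1-n/2}-T\quad\text{on }B_{\sqrt T}.$$
Fixing $T$ small, we get $B_{4b}\subset D$ for a constant $b>0$.

Harnack's inequality and the gradient estimate, applied at radius comparable to $\sqrt{w(x)}$, show that $|\nabla w|^2/w$ is bounded on $D$ for fixed $r,t$. Take smooth convex $\zeta_s$ vanishing on $[0,s]$, with $\zeta_s'=1$ beyond $2s$ and $\zeta_s''\le2/s$.

Let $f$ be admissible on $D$ with $v=|\nabla f|^2\in L^1(D)$. Apply (B) with the test function $\zeta_s(w)$ and let $s\to0$. The term containing $\zeta_s''$ vanishes by dominated convergence, and we obtain
$$\int v\mu\le\int_Dv.\tag{5.2}$$

**Step 3: harmonic replacement.** Let $f$ be harmonic in $D\cap\Omega$ with $f-\varphi_+\in W^{1,2}_0(D\cap\Omega)$. Since $\varphi_+$ is subharmonic, $f\ge\varphi_+$, and $f$ is admissible on $D$. The Dirichlet principle gives $\int_Dv\le m(D)$. By (5.1) and (5.2),
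$$\varepsilon_0^{-1}\int v\mu\le1+Cr^2.\tag{5.3}$$

On $B_b(o_b)\subset D\cap\Omega$, comparison gives $f-\varphi\ge\frac{cr}{4n}(b^2-d_{o_b}^2)$. So $f(o_s)\ge(1+c_1r)s$ for $0<s\le b$, with $c_1>0$. If $v$ is bounded near $o$, then $f$ is Lipschitz there and $f(o)=0$. In all cases,
$$\operatorname*{ess\,sup}_{B_s}v\ge(1+c_1r)^2\quad\text{for all small }s.\tag{5.4}$$

Take a test function $\zeta$ equal to 1 on $B_{2b}$ and supported in $B_{3b}$. For $x\in B_b$, apply (B) with $\zeta H_s(x,\cdot)$. The Gaussian bounds give
$$\partial_sP_s(\zeta v)(x)\ge-\kappa P_s(\zeta v)(x)-C.$$
Hence $v\le e^{\kappa t}(P_t(\zeta v)+Ct)$ a.e. on $B_b$. The right side is continuous. At $o$ it is at most $1+Cr^2+o(1)$ as $t\to0$, by (5.3) and the Gaussian bound outside $B_{t^{1/4}}$. With (5.4) this gives $(1+c_1r)^2\le1+Cr^2$, which is false for small $r$. ∎

## 6. From Laplacian comparison to doubling

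**Proposition 9.** If (L) and (T) hold, then $\hat X$ is RCD$(K,n)$.

*Proof.* The double is proper and geodesic, with at most exponential volume growth. It has the Sobolev-to-Lipschitz property by (3.2) and (F5). By [EKS] and [CM, Li], it suffices to prove
$$\tfrac12\int|\nabla F|^2\Delta\Phi\ge\int\Phi\Big(\langle\nabla F,\nabla\Delta F\rangle+K|\nabla F|^2+\tfrac1n(\Delta F)^2\Big)\tag{6.1}$$
on $\hat X$. By semigroup mollification, we may assume that $F=h\pm g$ and $\Phi=\phi\pm\psi\ge0$, and all their iterated Laplacians, lie in $L^2\cap L^\infty$.

Lemma 2(a) gives $|g|+|\Delta g|+|\psi|\le C\rho$. By the gradient estimate, $h,g,\phi,\psi$ and their Laplacians are Lipschitz. Multiplying $\Phi$ by even cutoffs, we may assume that it has compact support and that $\phi$ is a test function. Put $v=|\nabla g|^2$ and $\partial_\rho=\langle\nabla\rho,\nabla\cdot\rangle$.

**Step 1: orthogonality at the boundary.** If $\chi$ is Lipschitz with bounded Laplacian on $X$, then on bounded sets
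$$\frac1s\int_{\{\rho<s\}}\big(|\partial_\rho\chi|+|\langle\nabla\chi,\nabla g\rangle|\big)\to0\quad\text{as }s\to0.\tag{6.2}$$
Indeed, at a regular boundary point, blow-ups of $\chi$ are Lipschitz Neumann harmonic functions on the half-space, hence independent of $z_n$. Blow-ups of $g$ and $\rho$ are multiples of $z_n$. Gradients converge strongly, by (F6) and $|\nabla\rho|=1$. So the mean of the integrand on $B_{2s}(x)$ tends to zero for $\sigma$-a.e. $x$. Now use (T), Fubini and dominated convergence.

**Step 2: the sign of the flux.** This is a version of Almgren's frequency argument. Write $[k](s)$ for the coarea density of $\rho_\#(k\,m)$. For $k\ge0$ in $W^{1,2}_{loc}(\Omega)$ with bounded support, (L) gives
$$[k]'\le[\partial_\rho k]-Ks[k].\tag{6.3}$$
Together with the tubular volume bound, this shows that $[1_B]$ is bounded near 0 for each ball $B$.

For a compactly supported Lipschitz $\chi\ge0$, put
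$$V=[\chi v],\qquad J=[\chi g\,\partial_\rho g],\qquad P=[\chi g^2],\qquad\mathcal F=[\chi\,\partial_\rho v].$$
Let $\epsilon(s)$ be $s$ plus the supremum over $(0,s]$ of the left side of (6.2). It is bounded, and it tends to zero if $\chi$ is a test function. Integration by parts, (6.3) and Cauchy–Schwarz give, for a.e. small $s$,
$$J(s)=\int_0^sV+O(s^2\epsilon(s)),\qquad P(s)\le2\int_0^s(s-t)V(t)\,dt+Cs^3\epsilon(s),\qquad J^2\le PV.$$
Substitute the first two relations into the third, write $V(t)=V(s)+(V(t)-V(s))$, and discard a square. This gives
$$V(s)\int_0^st\,\big(V(t)-V(s)\big)\,dt\le Cs^3\epsilon(s).\tag{6.4}$$

Suppose $\mathcal F\le-c$ near 0. Then (6.3) gives $V(t)-V(s)\ge c(s-t)-Cs\epsilon(s)$ for a.e. $t<s$. If $c>C\epsilon(0+)$, it follows that $V_0:=\operatorname{ess\,liminf}_{t\to0}V(t)>0$. Then (6.4) yields $c\le C(1+V_0^{-1})\epsilon(0+)$. We conclude:

- $\mathcal F$ cannot tend to $-\infty$ at 0;
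- if $\chi$ is a test function, $\mathcal F$ cannot have a negative limit at 0.

The interior Bochner inequality gives
$$\mathcal F'\ge\big[\langle\nabla\chi,\nabla v\rangle+\chi(2|\operatorname{Hess}g|^2-C)\big].$$
When $\chi$ is the square of a Lipschitz cutoff, the right side is at least $[\chi|\operatorname{Hess}g|^2]-C$. So $\operatorname{Hess}g$ is square integrable on bounded sets, and $v\in W^{1,2}_{loc}(X)$ by Lemma 1. For $\chi=\phi$ the right side is now integrable. Hence $\mathcal F(0+)$ exists and is nonnegative.

**Step 3: conclusion.** Put $\theta=\langle\nabla h,\nabla g\rangle$, so that $\Gamma:=|\nabla F|^2=|\nabla h|^2+v\pm2\theta$. Let $\eta_s=\min(1,(\rho/s-1)_+)$. By (6.2), $\int|\theta||\nabla\eta_s|\to0$ on bounded sets. So we may integrate both the even and the odd part by parts:
$$\int\Gamma\,\Delta\Phi=-\int\langle\nabla\Gamma,\nabla\Phi\rangle.$$

Test the interior Bochner inequality on the two copies with $\eta_s\Phi$. Then (6.1) follows provided that
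$$\tfrac12\int_{\hat X}\Phi\langle\nabla\eta_s,\nabla\Gamma\rangle=\int_X\phi\langle\nabla\eta_s,\nabla|\nabla h|^2\rangle+\int_X\phi\langle\nabla\eta_s,\nabla v\rangle+2\int_X\psi\langle\nabla\eta_s,\nabla\theta\rangle$$
has nonnegative lower limit. The first term does, by Bochner's inequality on $X$ tested with $\phi(1-\eta_s)$. The second tends to $\mathcal F(0+)\ge0$. The third tends to zero, since $|\psi|\le C\rho$ and $|\nabla\theta|\in L^2_{loc}(X)$. ∎

## 7. Proof of Theorem B

We argue by induction on $n\ge2$.

### Step 1: cones with boundary satisfy (L)

For $n=2$ they are convex sectors, so $\rho$ is concave. For $n\ge3$, let $C(Z)$ be a noncollapsed RCD$(0,n)$ cone with boundary. That boundary is $C(\partial Z)$, so the double is $C(\hat Z)$. It is RCD$(0,n)$ by induction and (F1).

By (3.2), odd extensions of admissible functions are harmonic on the double. Bochner's inequality there gives (B), and Proposition 8 gives (L).

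### Step 2: (T) implies (B)

Let $f$ be admissible on $O$. With $\delta$ from Proposition 3, put
$$\Sigma=\{x\in\partial X:\Theta(x)\le\tfrac12-\delta\}.$$
This set is closed, and (4.1) holds on $O\setminus\Sigma$. Fix a compact $S\subset\Sigma\cap O$, and put $\mathcal M(x,r)=r^{n-4}\sup_{B_{4r}(x)}f^2$. We use a weighted form of Federer's dimension reduction.

Call $P\subset S$ *$\eta$-pinched* if there are $\theta$ and $r_P\in(0,1)$ such that all balls centred in $P$ of radius below $r_P$ have volume ratio within $\eta$ of $\theta$. For every $\eta>0$, the set $S$ is a countable union of such sets.

**Claim.** For some $\eta>0$ the following holds. If $P$ is $\eta$-pinched, $x\in P$ and $r<\eta r_P$, then $P\cap B_r(x)$ is covered by finitely many balls $B_{r_i}(x_i)$ with
$$x_i\in P,\qquad r_i\le r/2,\qquad\sum_i\mathcal M(x_i,r_i)\le\tfrac12\mathcal M(x,r).$$

Suppose not, and take counterexamples with $\eta\to0$. Normalize $r=1$ and $\sup_{B_4(x)}f=1$. The spaces subconverge to a cone $Y$ of density $\theta\le\frac12-\delta$. All limit points of the pinched sets are vertices, so they lie in the Euclidean factor $\mathbb R^l$ of vertices. Since $\theta<\frac12$, we have $l\le n-2$.

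By (T) and (F2), the boundaries converge, and the vertices lie in $\partial Y$. By (F5), the functions subconverge uniformly on $B_3$ to some $f_\infty$ that is harmonic off $\partial Y$ and zero on it. Cover $\mathbb R^l\cap\bar B_1$ by $C\lambda^{-l}$ balls of radius $\lambda$.

- If $l\le n-3$, Step 1 and Lemma 2(a) give $f_\infty\le C\rho$ on $B_2$. The sum of the $\mathcal M$'s is at most $C\lambda^{n-2-l}\le C\lambda$.
- If $l=n-2$, then $Y$ is a Euclidean wedge of angle $2\pi\theta<\pi$, and $f_\infty\le C\,d(\cdot,\mathbb R^l)^{1/(2\theta)}$ on $B_2$. The sum is at most $C\lambda^{1/\theta-2}$.

For small $\lambda$ the cover, with doubled radii, transfers to the approximating spaces and gives a contradiction. This proves the claim.

Iterate the claim on each pinched set and use compactness. We obtain finite covers of $S$ with arbitrarily small radii and arbitrarily small $\sum\mathcal M(x_i,r_i)$. Let $\psi$ be the minimum of the standard cutoffs that vanish on $B_{r_i}(x_i)$ and equal 1 outside $B_{2r_i}(x_i)$. Then $\psi\to1$ a.e., and Caccioppoli's inequality gives
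$$\int v|\nabla\psi|^2\le C\sum_i\mathcal M(x_i,r_i)\to0.$$

Given $\phi$, take $S=\Sigma\cap\operatorname{supp}\phi$. Recall that $|\nabla v|\le2\sqrt v\,|\operatorname{Hess}f|$. Testing (4.1) with $\phi^2\psi^2$ shows that $|\operatorname{Hess}f|\in L^2_{loc}(O)$. Testing with $\phi\psi$ then extends (4.1) to all of $O$.

Lemma 1 gives $\sqrt{1+v}\in W^{1,2}_{loc}(O)$. Hence $\int v\Delta\phi=-\int\langle\nabla v,\nabla\phi\rangle$ for test functions, and (B) follows.

### Step 3: (T) always holds

Consider sequences of noncollapsed RCD$(-o(1),n)$ spaces with points $x_k\in\partial X_k$ such that $\sigma(B_1(x_k))\to0$. Let $\theta^*$ be the supremum of $\liminf m(B_1(x_k))/\omega_n$ over all such sequences, and put $\theta^*=0$ if there are none.

By rescaling and Bishop–Gromov, (T) holds near any boundary point of density greater than $\theta^*$, in any space. So it suffices to show that $\theta^*=0$.

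Suppose $\theta^*>0$. A diagonal sequence attains it. Moving the centres and shrinking the balls slightly, we may assume that each $x_k$ is a regular boundary point. Fix a small $\varepsilon_0>0$ and put
$$r_k=\sup\{r\le1:\sigma(B_r(x_k))\ge\varepsilon_0r^{n-1}\}.$$
Then $r_k>0$ by (F2), and $r_k\to0$. After dividing distances by $r_k$, the spaces subconverge to an RCD$(0,n)$ space $(Y,y)$. Its asymptotic volume ratio is at least $\theta^*$, and
$$\sigma(\bar B_1(y))\ge\varepsilon_0,\qquad\sigma(B_R(y))\le\varepsilon_0R^{n-1}\quad\text{for }R>1.$$

We check that $Y$ satisfies (L). If some point of $Y$ has density at most $\theta^*$, then its volume ratio is constant. So $Y$ is a cone, and Step 1 applies. Otherwise $Y$ satisfies (T), and Step 2 and Proposition 8 apply.

Lemma 2(b), with $R\to\infty$, now gives $\theta^*\le C(n)\varepsilon_0$. This is false for small $\varepsilon_0$, so $\theta^*=0$.

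Thus every $X$ satisfies (T), which with (F2) is statement 3. Step 2 and Proposition 8 give statement 2, and Proposition 9 gives statement 1. This completes the induction. ∎
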